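\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Main}{Main Theorem}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Hawking Effect for Interacting Fields]{Local $S$-Matrices and
the Hawking Effect for Interacting Quantum Fields:\\
Relaxation on Kerr--de Sitter Backgrounds}
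\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the late-time behaviour of a self-interacting scalar quantum
field on four dimensional subextremal Kerr--de Sitter black holes, to all
orders of renormalized perturbation theory. The causal factorization of
local $S$-matrices turns the interacting time evolution into a semigroup on
a Fr\'echet space of smooth functions. On this space the renormalized
interaction acts, at each order, as a continuous operator. For masses
$0<m^2\le\sqrt2\,\Lambda$, which include conformal coupling, we prove that
exactly one stationary state is Hadamard across both future horizons, and
that every Hadamard state approaches it exponentially fast. Loop
corrections to the Hawking radiation therefore have no secular growth.

For the massless minimally coupled field secular terms do occur. We show
that one evolution equation in a single variable generates all of them, and
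that the leading ones obey a Langevin equation whose noise is fixed by the
areas and temperatures of the horizons. Without the black hole, this proves
Starobinsky's stochastic description of inflation at every order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The radiation of black holes \cite{Haw} is by now well understood for
linear fields. Whatever the state of the field was during the collapse, it
approaches at late times a stationary state, the Unruh state \cite{Unr},
which carries the Hawking flux. The fields of nature interact, however, and
for interacting fields on a four dimensional black hole this statement has,
to our knowledge, not been proved even in perturbation theory. It is not
evident that it holds. The Hawking quanta scatter off each other for an
infinite time and are out of equilibrium, and in such situations loop
corrections often grow with time. Growth of this kind has been reported for
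asymptotically flat collapse \cite{AGP}.

We settle the question for black holes with cosmological constant
$\Lambda>0$. Consider a real scalar field $\varphi$ of mass $m$ with
interaction $\lambda V$, in a region which contains the exterior of the
black hole and extends across the future horizons. A curvature coupling is
absorbed in $m^2$, so conformal coupling means $m^2=2\Lambda/3$. We write
$A_t$ for the time translate of an observable $A$. Expectation values are
formal power series in $\lambda$, and estimates refer to each coefficient,
with constants depending on the order, the state and the observable.

\begin{Main}
Let the background be a subextremal Kerr--de Sitter space-time or de Sitter
space. There is $\alpha>0$, depending only on the background and on $m$,
such that the following holds at every order in $\lambda$.
\begin{itemize}
\item[(A)] Let $0<m^2\le\sqrt2\,\Lambda$, or let $m>0$ and the background
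be nonrotating. Let $V$ be any real polynomial in $\varphi$ and its
derivatives. The interacting theory has exactly one stationary Hadamard
state $\omega_U$, and
\[
\omega(A_t)=\omega_U(A)+O(e^{-\alpha t})
\]
for every Hadamard state $\omega$ and every observable $A$.
\item[(B)] Let $m=0$ and let $V$ be a real polynomial in $\varphi$ of degree
$q\ge2$, with leading monomial $V_q$. Then $\omega(A_t)$ is a polynomial in
$t$ up to $O(e^{-\alpha t})$. All these polynomials are generated by one
evolution equation in a single variable. For correlation functions of
powers of $\varphi$ the leading terms are those of the Langevin equation
\begin{equation}\label{E:langevin}
dZ=-\lambda\gamma V_q'(Z)\,dt+\sqrt{2D}\,dW,\qquad
\gamma=\frac{\cV}{\cA},\qquad
D=\frac1{\cA^2}\sum_i\frac{\kappa_i}{2\pi}\cA_i .
\end{equation}
Here $\cA_i$ and $\kappa_i$ are the areas and surface gravities of the
horizons, $\cA=\sum_i\cA_i$, and $\cV$ is the space-time volume of the
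exterior per unit time.
\end{itemize}
\end{Main}

The precise versions are Theorems \ref{T:unruh}, \ref{T:markov} and
\ref{T:leading}. The observables include all renormalized composite fields,
in particular the stress tensor. The states include those which result from
a collapse, provided that the region considered is exactly Kerr--de Sitter
from some time on. The bound on $m$ enters only through classical mode
stability.

Let us compare this with earlier work. For free fields, Fredenhagen and
Haag \cite{FH} derived the radiation from the short distance behaviour of
the state; see \cite{Dro} for exponential rates and \cite{Univ} for a recent
treatment of the full limit state. Free Unruh states were constructed in
\cite{DMP,HWZ,Kle}, and \cite{HWZ} exploits the classical decay of
differences of Hadamard two-point functions, as we shall do at order
$\lambda^0$. For interacting fields there are arguments for thermal
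equilibrium \cite{GP,Sew} and a low order computation in two dimensions
\cite{LU}. The closest results to (A) are the all-order no-hair theorems of
Hollands \cite{Hol} and of Marolf and Morrison \cite{MM}. They concern
massive fields on exact de Sitter space and rest on its Euclidean section.
On Minkowski space, return to equilibrium is known for spatially localized
interactions, and it can fail when the localization is removed \cite{DFP}.

On de Sitter space with Hubble constant $H$ one has $\gamma=1/3H$ and
$D=H^3/8\pi^2$, and (\ref{E:langevin}) is Starobinsky's equation
\cite{Sta,SY}. Arguments that it sums the leading infrared logarithms were
given in \cite{TW,GS,BS}. Mirbabayi \cite{Mir} argued diagrammatically for
an evolution equation to all orders, with essentially the power counting
which we prove in Section 7. These works do not aim at mathematical control
of the renormalized expansion. For nonrotating black holes the classical
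drift appears in \cite{GKT}, and linear growth of the free two-point
function was found numerically and by an analytic approximation in
\cite{NPA}.

What makes the black hole harder than de Sitter space? Its two horizons in
general have different temperatures and angular velocities, so no
equilibrium state and no Euclidean section are available. A Feynman diagram
must then be integrated over the whole Lorentzian history. Its integrand is
a renormalized product of distributions whose singularities never leave the
region, because null geodesics are trapped, and whose frequencies are
shifted exponentially along the horizons.

We avoid such estimates by means of two ideas of Brunetti and Fredenhagen
\cite{BF}. The first is that a change of the interaction in the past acts
on later observables by conjugation with a local unitary. As Fredenhagen
and Lindner saw on Minkowski space \cite{FL}, the interacting time
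translation is therefore the free one corrected by a cocycle, whose
generator $K$ is localized in a fixed time slab. The second is that
renormalized local operators preserve a microlocal domain of smoothness. We
use a dual form of it. A Hadamard state is a sequence of \emph{smooth}
solutions of the wave equation, its normal ordered $n$-point functions, and
multiplication by $K$ acts on such sequences continuously in the $C^\infty$
topology. All ultraviolet questions are disposed of by this one statement.
What remains is the perturbation theory of a semigroup with a spectral gap,
and the gap is supplied by the classical results of Petersen and Vasy
\cite{PV} and Hintz \cite{Hin2}. Derivatives are lost at each step, but at
a fixed order there are only finitely many steps.

Section 2 collects the classical facts. In Section 3 we introduce the space
of Hadamard functionals and prove the continuity lemma. Section 4
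constructs the interacting semigroup, and Section 5 separates its decaying
part by induction on the order. Parts (A) and (B) are proved in Sections 6
and 7. Section 8 lists what remains open.

\section{The Background and Its Classical Waves}

The signature is $(-,+,+,+)$ and $P=-\square_g+m^2$. We write
$E=E_{ret}-E_{adv}$ for the difference of the Green operators of $P$. The
mass is always one of those allowed in the Main Theorem.

\subsection{Geometry}
On Kerr--de Sitter space-time we use the coordinates of
\cite[Sect.~1.1]{PV}. They are regular across the future event horizon
$r=r_e$ and the future cosmological horizon $r=r_c$, the level sets of $t$
are spacelike, and $\partial_t,\partial_\phi$ are Killing fields. Put
$X_\epsilon=(r_e-\epsilon,r_c+\epsilon)\times S^2$. On de Sitter space we use
\[
g=-dt^2+(dx-Hx\,dt)^2,\qquad r=|x|,\qquad
X_\epsilon=\{r<H^{-1}+\epsilon\},
\]
so that $Ht$ is the logarithm of the scale factor. Fix a small
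$\epsilon_0>0$ and set
\[
X=X_{\epsilon_0},\qquad N=(0,\infty)\times X .
\]
Beyond a horizon the level sets of $r$ are spacelike, and future directed
causal curves move away from the horizon. Hence a past directed causal
curve which starts over $X_\epsilon$ stays over $X_\epsilon$. Since $t$ is a
time function, causal diamonds are relatively compact and $N$ is globally
hyperbolic. The translations $\tau_s(t,x)=(t+s,x)$, $s\ge0$, are isometric
embeddings of $N$ into itself with causally convex images.

On a level set of $t$ write $\partial_t=\nu n+\beta$, with future unit normal
$n$, lapse $\nu$ and shift $\beta$. Gradients, divergences and integrals over
$X$ refer to the induced metric. Let $B\subset X$ be the compact region
bounded by the horizons. The $\cA_i$ are the areas of the components of
$\partial B$, and $\cV=\int_B\nu$. Let $\rho$ be the signed distance from
$\partial B$, positive in $B$.

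Each horizon is normal to a Killing field
$\xi=\partial_t+\Omega_i\partial_\phi$, with $\Omega_i$ constant, and its
surface gravity is defined by $d\,g(\xi,\xi)=-2\kappa_i\,g(\xi,\cdot)$. Near
that horizon put
\[
Y=\nu\nabla\rho-\beta-\Omega_i\partial_\phi,\qquad\text{so that}\qquad
\xi=\nu(n+\nabla\rho)-Y .
\]
On $\partial B$ the vector $\xi$ is null and orthogonal to $\partial B$, so it
equals $\nu(n\pm\nabla\rho)$. The sign is $+$, since $\xi\rho=0$ and
$n\rho<0$. Differentiating $g(\xi,\xi)=-2\nu\,Y\cdot\nabla\rho+|Y|^2$ along
$\nabla\rho$ we obtain
\begin{equation}\label{E:Y}
Y|_{\partial B}=0,\qquad Y\cdot\nabla\rho=\kappa_i\rho+O(\rho^2).
\end{equation}

\subsection{A conserved charge and the decay of solutions}
For $m=0$, a function $u$ and its normal derivative $\pi=nu$ satisfy
\begin{equation}\label{E:system}
\partial_tu=\nu\pi+\beta\cdot\nabla u,\qquad
\partial_t\pi=\dv(\nu\nabla u+\beta\pi)+\nu Pu .
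\end{equation}

\begin{Lemma}\label{L:charge}
Let $m=0$ and $Q_t(u)=\int_B\pi+\int_{\partial B}u$, evaluated at time $t$.
Then $\frac{d}{dt}Q_t(u)=\int_B\nu Pu$ for $u\in C^\infty(N)$.
\end{Lemma}
\begin{proof}
By (\ref{E:system}) and (\ref{E:Y}) the boundary term in
$\frac d{dt}\int_B\pi$ is
\[
-\int_{\partial B}\nu(\nabla\rho\cdot\nabla u+\pi)=-\int_{\partial B}\xi u
=-\frac d{dt}\int_{\partial B}u ,
\]
because $\partial_\phi u$ integrates to zero over each component.
\end{proof}

Let $\Sol$ be the Fr\'echet space of smooth complex solutions of $Pu=0$ on
$N$, with the topology of $C^\infty(N)$. For $m=0$ the charge $Q=Q_t$ is
conserved on $\Sol$, and $Q(1)=\cA$. Define a projection $p$ on $\Sol$ by
\[
p=0\quad(m>0),\qquad pu=\cA^{-1}Q(u)\cdot1\quad(m=0).
\]
For $m=0$ and $f\in C_c^\infty(N)$, the Lemma applied to $E_{ret}f$ gives
\begin{equation}\label{E:drift}
pEf=\cA^{-1}\int dt\int_B\nu f .
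\end{equation}

We use the following known results.
\begin{itemize}
\item[\bf C1.] {\bf Expansion} \cite[Thm.~1.5]{PV}. On subextremal Kerr--de
Sitter space-time let $\epsilon>0$ be small, and let $\alpha_0>0$ be
sufficiently small. Suppose that $u$ is smooth on
$\mathbb R\times\overline{X_\epsilon}$, vanishes for $t\le0$, and that $Pu$ has
compact support. Then $u$ is a sum of generalized quasinormal modes, taken
from the finitely many frequencies with ${\rm Im}\,\sigma>-\alpha_0$, and of
a remainder which lies in $e^{-\alpha_0t}H^s(\mathbb R\times X_\epsilon)$ for
every $s$.
\item[\bf C2.] {\bf Mode stability} \cite[Thms.~1.1, 1.2]{Hin2}. For
$0\le m^2\le\sqrt2\,\Lambda$ there is no nonzero solution $e^{-i\sigma t}v(x)$
with ${\rm Im}\,\sigma\ge0$ which is smooth across the horizons, except for the
constants when $m=0$. Without rotation this holds for all $m\ge0$
\cite[Sects.~1.1, 1.2]{Hin1}.
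\item[\bf C3.] {\bf De Sitter space} \cite{Vas}. In the coordinates
$\eta=e^{-Ht}$, $y=\eta x$, a global smooth solution has the form
$\eta^{s_-}v_-+\eta^{s_+}(v_++v_0\log\eta)$, where
$s_\pm=\frac32\pm(\frac94-m^2/H^2)^{1/2}$ and $v_\pm,v_0$ are smooth up to
$\eta=0$.
\end{itemize}

\begin{Prop}\label{P:decay}
For some $\alpha_0>0$ the operators $e^{\alpha_0t}(\tau_t^*-p)$, $t\ge0$, are
equicontinuous on $\Sol$.
\end{Prop}
\begin{proof}
By the Banach--Steinhaus theorem it suffices to bound each orbit. In the
black hole case, cut off $u\in\Sol$ at early times and apply {\bf C1}, with
$\epsilon<\epsilon_0$ and with $\alpha_0$ so small that only frequencies
with ${\rm Im}\,\sigma\ge0$ occur. The modes of \cite{PV} refer to a Killing
field $\partial_t+c\,\partial_\phi$. On each azimuthal Fourier component this
shifts $\sigma$ by a real number, so {\bf C2} applies to them. For $m>0$ no
mode is left. For $m=0$ the constants are left. A proper generalized mode
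would give, after averaging over $\phi$, a solution $t+v(x)$. Its charge
would be $\cA t+{\rm const}$, contrary to Lemma~\ref{L:charge}.

By Sobolev embedding, $u$ thus tends to a constant over $X_\epsilon$, with
all derivatives, at the rate $\alpha_0$. The constant is $pu$; for $m=0$ this
follows from conservation of $Q$. Further beyond a horizon, $u$ is determined
by its data on a spacelike level set of $r$ inside $X_\epsilon$, during a
bounded interval of $t$. By stationarity the estimates for this Cauchy
problem are uniform in $t$, so the decay extends to compact subsets of $X$.

On de Sitter space $u$ agrees over $X_\epsilon$, for $t\ge1$, with a global
solution. The claim follows from {\bf C3}, since
$\partial_t=-H(\eta\partial_\eta+y\cdot\partial_y)$,
$\partial_x=\eta\partial_y$ and $|y|=O(\eta)$.
\end{proof}

From now on $\alpha$ is any fixed number in $(0,\alpha_0)$.

\section{Hadamard Functionals and Microlocal Analysis}

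\subsection{The Wick algebra and its smooth dual}
This subsection applies to any globally hyperbolic space-time. Let
$\Gamma_\pm$ be the closed light cones in the cotangent spaces. A
\emph{Hadamard function} is a distributional bisolution $w$ with real
symmetric part and with $w(x,y)-w(y,x)=-iE(x,y)$, which satisfies
Radzikowski's condition \cite{Rad}. In particular
\begin{equation}\label{E:wf}
(x,k;y,k')\in\WF(w)\quad\Longrightarrow\quad
0\ne k\in\Gamma_+,\quad 0\ne k'\in\Gamma_- .
\end{equation}
Any two Hadamard functions differ by a smooth bisolution, and some of them
are two-point functions of quasifree states \cite{Ger}.

The Wick algebra $\cW$ \cite{DF2,HW1} consists of the finite sums
$F(\varphi)=\sum_n\langle f_n,\varphi^{\otimes n}\rangle$. Here $f_n$ is a
compactly supported symmetric distribution on $N^n$ whose wave front set
avoids $\Gamma_+^n\cup\Gamma_-^n$. The involution is complex conjugation,
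and the product is given by Wick's theorem,
\begin{equation}\label{E:wick}
FG=\sum_k\frac1{k!}\langle F^{(k)},w^{\otimes k}G^{(k)}\rangle .
\end{equation}
It is sequentially continuous in the H\"ormander topology. The algebras for
$w$ and $w+d$ are identified by
$\exp\frac12\langle d,\delta^2/\delta\varphi^2\rangle$.

\begin{Def}
A {\rm Hadamard functional} is a linear form
$u(F)=\sum_n\langle f_n,u_n\rangle$ on $\cW$, where $u_0\in\CC$ and each
$u_n\in C^\infty(N^n)$ is symmetric and solves the wave equation in every
variable. The space $\cS$ of all of them carries the Fr\'echet topology of
$\prod_nC^\infty(N^n)$. We write $\tr u=u(1)=u_0$.
\end{Def}

The space $\cS$ does not depend on $w$. Its normalized positive elements are
the Hadamard states of the free field \cite{HR,San}, and they include the
quasifree ones. All its elements vanish on the ideal generated by the field
equation, so it does not matter whether this ideal is divided out.

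The next statement is the dual form of the invariance of the microlocal
domain of smoothness in \cite{BF}, supplemented by continuity.

\begin{Lemma}\label{L:mult}
Let $A\in\cW$. For $u\in\cS$ the forms $F\mapsto u(AF)$ and $F\mapsto u(FA)$
belong to $\cS$ and depend continuously on $u$.
\end{Lemma}
\begin{proof}
We may assume that $A$ has a single kernel $a$, in $l$ variables. If $F$ has
smooth kernels, (\ref{E:wick}) gives $u(AF)=\sum_n\langle f_n,v_n\rangle$.
Here $v_n(x)$ is a finite linear combination of symmetrizations of the
distributions $\int a(y)I(y,x)\,dy$ with
\[
I(y,x)=w(y_1,x_1)\cdots w(y_k,x_k)\,
u_{l+n-2k}(y_{k+1},\dots,y_l,x_{k+1},\dots,x_n).
\]
Let $(\eta,\zeta)$ be a covector in $\WF(I)$, with $\eta$ dual to $y$. Since
$u$ is smooth, (\ref{E:wf}) shows that $\eta$ and $\zeta$ are both nonzero
and that $\eta\in\Gamma_+^l$. But $\WF(a)$ avoids $\Gamma_-^l$. By
\cite[Thm.~8.2.13]{Hor} the integral exists and has empty wave front set.
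It solves the wave equation in each $x_i$, because $I$ does. Hence
$v\in\cS$. The identity $u(AF)=v(F)$ extends to all $F\in\cW$ by
approximating the kernels in the H\"ormander topology.

For each $F$ the number $v(F)=u(AF)$ is continuous in $u$. So the map
$u\mapsto v$ has a closed graph and is continuous. For right multiplication
exchange $\Gamma_+$ and $\Gamma_-$.
\end{proof}

We write $A^\sharp$ for the operator $u\mapsto u(A\,\cdot\,)$.

\subsection{The free evolution}
The estimates of Proposition~\ref{P:decay} can be applied in one variable of
$u_n$ at a time, the others being parameters. A telescoping sum then shows
that
\begin{equation}\label{E:tensor}
e^{\alpha_0t}(\tau_t^*-\Pi)\ \text{ is equicontinuous on }\cS,\qquad
(\Pi u)_n=p^{\otimes n}u_n ,
\end{equation}
where $\tau_t^*$ acts in all variables.

This allows a convenient choice of $w$. For any Hadamard function put
$s=(\partial_t+\partial_{t'})w$. It is real and symmetric, since $E$ is
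invariant. Its wave front set is therefore invariant under exchange of the
arguments, and it obeys (\ref{E:wf}), so it is empty. Define the real
constant $D$ by
\begin{equation}\label{E:defD}
2D=p^{\otimes2}s .
\end{equation}
For $m>0$ it vanishes. For $m=0$ we shall show that it has the value
(\ref{E:langevin}). By (\ref{E:tensor}) we may add to $w$ the smooth bisolution
$\int_0^\infty\tau_t^*(s-2D)\,dt$. The new Hadamard function satisfies
$\tau_t^*w=w+2Dt$, and we use it from now on. It need not be positive.

Let $\partial F(\varphi)=\frac d{dz}F(\varphi+z)|_{z=0}$, with $z$ constant.
This is a derivation of $\cW$. For $m=0$ its transpose $\delta$ preserves
$\cS$; it is given by $(\delta u)_n=n\Sym(1\otimes u_{n-1})$ and commutes
with $\tau_t^*$ and $\Pi$. The $*$-endomorphism of $\cW$ induced by $\tau_t$,
and its transpose, are
\begin{equation}\label{E:free}
\theta_tF=(e^{Dt\partial^2}F)\circ\tau_t^*,\qquad
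T_tu=u\circ\theta_t=e^{Dt\delta^2}\tau_t^*u .
\end{equation}
The exponentials are absent for $m>0$, and for $m=0$ they are finite sums
in each component. The semigroup $T_t$ commutes with $\Pi$. Its generator
$\cG_0$ is a continuous operator on $\cS$, since differentiation is
continuous on smooth functions.

Call a family $(Y_t)_{t\ge0}$ of operators on $\cS$ \emph{tempered} if for
every continuous seminorm $|\cdot|$ there are another one $|\cdot|'$ and an
exponent $b$ with $|Y_tu|\le(1+t)^b|u|'$. Call it \emph{decaying} if
$e^{\alpha_0t}Y_t$ is tempered. Both classes are stable under composition
with tempered families, and each is stable under convolution in $t$. From
(\ref{E:tensor}) and (\ref{E:free}) we read off:

\begin{Lemma}\label{L:free}
Let $\Pi^\perp=1-\Pi$. The family $T_t\Pi^\perp$ is decaying. The operators
$T_t\Pi=e^{Dt\delta^2}\Pi$ make sense for all real $t$, and both families
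$T_{\pm t}\Pi$ are tempered. Moreover $\tr T_t\Pi=\tr$.
\end{Lemma}

\section{On a Local Formulation of the Interacting Dynamics}

\subsection{Local $S$-matrices}
A local functional is a finite sum $F=\sum_jf_j\cO_j$, with test functions
$f_j$ and monomials $\cO_j$ in $\varphi$ and its derivatives. Its support is
the union of the supports of the $f_j$. Renormalization provides symmetric
multilinear time-ordered products $\cT(F_1,\dots,F_n)\in\cW$, and with them
the formal series $S(F)=\sum_n\frac{i^n}{n!}\cT(F,\dots,F)$. They were
constructed in \cite{BF}, and in locally covariant form in \cite{HW2,HW3}.
We fix any such prescription and use the following properties.
\begin{itemize}
\item[\bf P1.] {\bf Causality}. If $\supp F$ does not meet $J^-(\supp F'')$,
then
\[
S(F+F'+F'')=S(F+F')S(F')^{-1}S(F'+F'').
\]
\item[\bf P2.] {\bf Unitarity}. $S(F)^*=S(F)^{-1}$ for real $F$.
\item[\bf P3.] {\bf Covariance}. $\cT$ is compatible with isometric embeddings
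which preserve the orientations and have causally convex image. In
particular $\theta_tS(F)=S(\tau_tF)$, where $\tau_tF$ has translated test
functions.
\item[\bf P4.] {\bf Wick expansion}. We need three of its consequences. For
$u\in\cS$, the value of $u$ on a product of time-ordered products is a
distribution in the test functions. Next, $e^{z\partial}S(F)=S(F(\cdot+z))$.
Finally $\cT(f\varphi)=\varphi(f)$, and $S(F+c)=e^{ic}S(F)$ if $c$ does not
depend on the field.
\end{itemize}

Let $V$ be a real polynomial in $\varphi$ and its derivatives, with smooth
coefficients independent of $t$. A \emph{coupling function} is a real smooth
$g$ whose support meets the past of every compact set in a compact set. For
compactly supported $g$ put
\[
S[g]=S(-\lambda gV),\qquad S_g(F)=S[g]^{-1}S(F-\lambda gV).
\]
By {\bf P1}, $S_g(F)$ depends only on the values of $g$ near $J^-(\supp F)$,
so it is defined for every coupling function. Suppose that $b$ is a real
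test function and that $\supp F$ does not meet $J^-(\supp b)$. Then {\bf P1}
gives $S(F-\lambda(g+b)V)=S(F-\lambda gV)S[g]^{-1}S[g+b]$ for compactly
supported $g$, and hence in general
\begin{equation}\label{E:past}
S_{g+b}(F)=U^{-1}S_g(F)U,\qquad U=S_g(-\lambda bV).
\end{equation}
This is the observation of \cite[Sect.~8]{BF}.

\subsection{Observables and states}
Fix $\epsilon<\epsilon_0$ and the region $O=(3,\infty)\times X_\epsilon$. Choose
a real smooth $\chi(t)$, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$, and a
real $h\in C_c^\infty(X)$ equal to $1$ near $\overline{X_\epsilon}$. The
algebra of observables $\mathfrak A\subset\cW[[\lambda]]$ is the $*$-algebra
generated by the Taylor coefficients in $F$ of $S_{\chi h}(F)$, with
$\supp F\subset O$. The first coefficients are the interacting fields
\[
\cO_{int}(f)=-i\frac d{dc}S_{\chi h}(cf\cO)\Big|_{c=0}.
\]
The function $h$ does not affect these observables, since it equals $1$ in
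the whole past of $O$.

Following \cite{DF1}, we call $u\in\cS[[\lambda]]$ a state if $u(1)=1$ and
each $u(A^*A)$ is the square of a real formal series. The \emph{Hadamard
states of the interacting theory} are the restrictions of such states to
$\mathfrak A$. The next lemma shows that this class covers any earlier
history of the space-time and any way of switching on the interaction.

\begin{Lemma}\label{L:history}
Let $N$ be a causally convex open subset of a globally hyperbolic
space-time $\tilde N$, to which $V$ has been extended. Let $g$ be a coupling
function on $\tilde N$ which equals $1$ near
$[3,\infty)\times\overline{X_\epsilon}$. Then there is a unitary
$U\in\cW(\tilde N)[[\lambda]]$ such that $S_g(F)=U^{-1}S_{\chi h}(F)U$
whenever $\supp F\subset O$.
\end{Lemma}
\begin{proof}
Let $\Sigma=\{3\}\times\overline{X_\epsilon}$. A past directed causal curve can
leave $O$ only through $\Sigma$, so $O\subset J^+(\Sigma)$ and
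$J^-(O)\subset O\cup J^-(\Sigma)$. By causal convexity
$J^+(\Sigma)\cap J^-(\Sigma)=\Sigma$. Extend $\chi h$ by zero. The compact set
$C=J^-(\Sigma)\cap\supp(g-\chi h)$ misses $\Sigma$, and hence it misses the
closed set $J^+(\Sigma)$. Choose a relatively compact neighbourhood of $C$
which misses $J^+(\Sigma)$ and whose past meets $N$ only in $t<4$. Let $b$ be
$g-\chi h$ times a cutoff which equals $1$ on $C$ and is supported in this
neighbourhood. Then $g=\chi h+b$ on $J^-(O)$, and $J^-(\supp b)$ misses $O$.
Now apply (\ref{E:past}).
\end{proof}

If $\tilde u\in\cS(\tilde N)[[\lambda]]$, then $\tilde u(U^{-1}\cdot\,U)$
restricts to an element of $\cS[[\lambda]]$ by Lemma~\ref{L:mult}. It takes
the same values on $\mathfrak A$ as $\tilde u$ takes on the corresponding
observables built from $S_g$. It therefore suffices to work on $N$.

\subsection{The interacting semigroup}
For $t\ge0$ let $\chi_t=\chi(\cdot-t)$ and, as in \cite{FL}, put
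\[
U_t=S[\zeta\chi_th]^{-1}S[\zeta\chi h],\qquad
\Theta_t(A)=U_t^{-1}\theta_t(A)U_t .
\]
Here $\zeta$ is a function of time which equals $1$ up to $t+3$ and vanishes
at late times. By {\bf P1} its choice is irrelevant. By {\bf P2} and {\bf P3},
$U_t$ is unitary and $U_{s+t}=\theta_s(U_t)U_s$. So $\Theta_t$ is a semigroup of
$*$-endomorphisms of $\cW[[\lambda]]$. Equation (\ref{E:past}), with
$g=\chi_th$ and $b=(\chi-\chi_t)h$, gives
\[
S_{\chi h}(\tau_tF)=U_t^{-1}S_{\chi_th}(\tau_tF)U_t=\Theta_t(S_{\chi h}(F)),
\qquad\supp F\subset O .
\]
Thus $A_t=\Theta_t(A)$ is the time translation of interacting observables.

By an \emph{operator series} we mean a formal power series in $\lambda$ whose
coefficients are continuous operators on $\cS$.

\begin{Prop}\label{P:generator}
The maps $M_tu=u\circ\Theta_t$ form a semigroup of operator series. Its
coefficients are locally equicontinuous and strongly smooth in $t$, and
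\begin{equation}\label{E:gen}
\frac d{dt}M_t=\cG M_t,\qquad (\cG u)(F)=(\cG_0u)(F)+u(i[K,F]).
\end{equation}
Here $K=i\frac d{dt}U_t|_{t=0}=\sum_{k\ge1}\lambda^kK_k$, with $K_k\in\cW$ and
$K_1=\cT(\dot\chi hV)$. Moreover $\tr\cG=0$.
\end{Prop}
\begin{proof}
Let $A$ be a product of time-ordered products, with test functions
$f_1,\dots,f_n$ supported in a fixed compact set. If $F$ is a product of
fields, then $u(AF)$ is continuous in each $f_j$ by {\bf P4}. Such $F$
separate the points of $\cS$. By the closed graph theorem and
Lemma~\ref{L:mult}, the multilinear map
$(f_1,\dots,f_n,u)\mapsto u(A\,\cdot\,)\in\cS$ is separately continuous. All
the spaces are Fr\'echet, so it is jointly continuous. The same holds for right
multiplication.

For bounded $t$ we can keep $\zeta$ fixed. The coefficients of $U_t^{\pm1}$ are
then finite sums of such products, with test functions depending smoothly on
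$t$. Since $M_tu=T_t(u(U_t^{-1}\cdot\,U_t))$, the regularity statements
follow. Differentiation at $t=0$ and the semigroup law give (\ref{E:gen}). The
formula for $K_1$ comes from
$U_t=1-i\lambda\cT((\chi-\chi_t)hV)+O(\lambda^2)$. Finally $\tr\cG=0$ because
$\Theta_t(1)=1$.
\end{proof}

\section{Inductive Separation of the Decaying Part}

We now bring $\cG$ into block diagonal form. The algebra is that of
degenerate perturbation theory \cite{Kat}. Lemma~\ref{L:free} takes the
place of a norm estimate for the resolvent.

\begin{Thm}\label{T:split}
There is an operator series $\Xi=1+O(\lambda)$ with $\tr\Xi=\tr$ such that
$\tilde\cG=\Xi^{-1}\cG\,\Xi$ and $\tilde M_t=\Xi^{-1}M_t\Xi$ commute with
$\Pi$. The coefficients of $\tilde M_t\Pi^\perp$ are decaying, and those of
$\tilde M_t\Pi$ are tempered. At first order,
$\tilde\cG_1\Pi=\Pi\cG_1\Pi$.
\end{Thm}
\begin{proof}
Suppose that $\cG'=\cG_0+O(\lambda)$ commutes with $\Pi$ modulo $\lambda^k$
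and satisfies $\tr\cG'=0$. For $k=1$ this is true of $\cG$. Let $J$ be the
coefficient of $\lambda^k$ in $\cG'$, and set
\begin{equation}\label{E:Z}
Z_k=\int_0^\infty\bigl(T_t\Pi^\perp J\,T_{-t}\Pi
-T_{-t}\Pi\,J\,T_t\Pi^\perp\bigr)\,dt .
\end{equation}
By Lemma~\ref{L:free} the integrand is decaying, so $Z_k$ is a continuous
operator. On the first product the commutator with $\cG_0$ acts as $d/dt$,
and on the second as $-d/dt$. Hence
\[
[\cG_0,Z_k]=-\Pi^\perp J\,\Pi-\Pi J\,\Pi^\perp .
\]
Therefore
\[
(1+\lambda^kZ_k)^{-1}\cG'(1+\lambda^kZ_k)
=\cG'+\lambda^k[\cG_0,Z_k]+O(\lambda^{k+1})
\]
commutes with $\Pi$ modulo $\lambda^{k+1}$, and its diagonal blocks of order
$k$ are those of $\cG'$. We have $\tr Z_k=0$, since $\tr T_t\Pi^\perp=0$,
$\tr T_{-t}\Pi=\tr$ and $\tr J=0$. So the new generator is again annihilated
by $\tr$, and the induction continues. Put
$\Xi=(1+\lambda Z_1)(1+\lambda^2Z_2)\cdots$.

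Differentiating $T_{t-s}\tilde M_s$ with respect to $s$ gives
\begin{equation}\label{E:duhamel}
\tilde M_t=T_t+\int_0^tT_{t-s}(\tilde\cG-\cG_0)\tilde M_s\,ds .
\end{equation}
This determines the coefficients of $\tilde M_t$ recursively and shows that
they commute with $\Pi$. Each coefficient of $\tilde M_t\Pi^\perp$ is a finite
sum of iterated convolutions of $T_t\Pi^\perp$, with fixed continuous
operators inserted between the factors. It is therefore decaying. The same
argument with $T_t\Pi$ gives temperedness.
\end{proof}

\section{The Interacting Unruh State}

In this section $m>0$. Then $\Pi u=(\tr u)\,u^0$, where $u^0=(1,0,0,\dots)$.
We define
\[
\omega_U=\Xi u^0\in\cS[[\lambda]] .
\]

\begin{Thm}[Main Theorem, part (A)]\label{T:unruh}
For all $u\in\cS[[\lambda]]$ and $A\in\cW[[\lambda]]$, at every order in
$\lambda$,
\begin{equation}\label{E:relax}
u(\Theta_tA)=u(1)\,\omega_U(A)+O(e^{-\alpha t}).
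\end{equation}
The functional $\omega_U$ is a state. Its restriction to $\mathfrak A$ is the
only stationary Hadamard state of the interacting theory.
\end{Thm}
\begin{proof}
Since $\tr\tilde\cG=0$, we have $\tilde\cG\Pi=\Pi\tilde\cG=0$, and so
$\tilde M_t\Pi=\Pi$. Thus
\[
M_tu=u(1)\,\omega_U+\Xi\tilde M_t\Pi^\perp\Xi^{-1}u ,
\]
and (\ref{E:relax}) follows from Theorem~\ref{T:split}. The same formula shows
that $M_t\omega_U=\omega_U$, as $\omega_U(1)=1$. If $u(1)=1$ and $u$ is
stationary on $\mathfrak A$, then (\ref{E:relax}) gives $u=\omega_U$ on
$\mathfrak A$.

Positivity needs an argument, since a coefficientwise limit of positive
formal series need not be positive. Let $\omega$ be a quasifree Hadamard
state of the free field and let $A\in\cW[[\lambda]]$. For integer $n$ write
$\theta_n(A)U_n=\sum_k\lambda^kB_k(n)$. Introduce a second real formal
variable $\lambda'$ and put $(Ru)(F)=u(U_1(\lambda')^*F\,U_1(\lambda))$. The
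cocycle identity gives
\[
\sum_{j,k}\lambda'^j\lambda^k\,\omega(B_j(n)^*B_k(n))
=\bigl((T_1R)^n\omega\bigr)\bigl(A(\lambda')^*A(\lambda)\bigr).
\]
The series $R$ has continuous coefficients and constant term $1$. A fixed
coefficient of $(T_1R)^n$ is thus a sum of polynomially many products. Each
product contains a bounded number of coefficients of $R$, taken from a finite
set and separated by operators $T_l$ with $l\le n$. As $T_l$ is tempered,
$\omega(B_j(n)^*B_k(n))$ grows at most polynomially in $n$.

For $\lambda'=\lambda$ the series equals $\omega(\Theta_n(A^*A))$. It has real
coefficients, and they converge to the coefficients $c_k$ of
$\omega_U(A^*A)$ by (\ref{E:relax}). Suppose that these do not all vanish, and
let $c_d$ be the first nonzero one. Now let $\lambda$ be a real \emph{number}
with $0<|\lambda|<1$, and put $B=\sum_{k\le d}\lambda^kB_k(n)\in\cW$. For
suitable constants $C$ and $b$,
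\[
0\le\omega(B^*B)\le c_d\lambda^d+Ce^{-\alpha n}+C|\lambda|^{d+1}n^b .
\]
Take $n=\lceil(d+1)\alpha^{-1}\log(1/|\lambda|)\rceil$. The last two terms are
then $o(|\lambda|^d)$ as $\lambda\to0$. Using both signs of $\lambda$, we find
that $d$ is even and $c_d>0$. Such a series has a real square root.
\end{proof}

We note three consequences. First, (\ref{E:relax}) applied to
$u=\omega_U(A'\,\cdot\,)$ shows that $\omega_U(A'A_t)$ tends exponentially to
$\omega_U(A')\omega_U(A)$. Second, by Lemma~\ref{L:history} and uniqueness,
the correlation functions of $\omega_U$ do not depend on $\chi$ and $h$.
Third, the free Unruh state is stationary and Hadamard across the future
horizons wherever it has been constructed \cite{Kle}, so by uniqueness it is
the zeroth order of $\omega_U$.

\section{Secular Terms of the Massless Field}

Now let $m=0$, and let $V$ be a real polynomial in $\varphi$ of degree
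$q\ge2$ with constant coefficients. The range $\cC$ of $\Pi$ consists of the
sequences of constants. We identify it with the dual of $\CC[z]$ by
$\mu(z^n)=\mu_n$. The continuous operators on $\cC$ are then the transposes
of the linear operators on $\CC[z]$, and $\delta$ is the transpose of
$\partial_z$.

\subsection{The diffusion constant}
We need one more known fact \cite{GW,Ger}. On a spacelike hypersurface, the
Cauchy data of the symmetric part of a Hadamard function are locally, modulo
smooth functions, the kernels of pseudodifferential operators
$c_{uu},c_{u\pi},c_{\pi u},c_{\pi\pi}$. The operators $c_{uu}$ and $c_{\pi\pi}$
have orders $-1$ and $1$, with principal symbols $\frac12|k|^{-1}$ and
$\frac12|k|$. The other two have order $-1$.

\begin{Prop}\label{P:D}
The constant {\rm(\ref{E:defD})} is $D=\cA^{-2}\sum_i\kappa_i\cA_i/2\pi$.
\end{Prop}
\begin{proof}
We have $2D\cA^2=(Q\otimes Q)(s)$. The charge is too singular to be applied
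to $w$ itself, so we smooth it. Let $\vartheta$ be smooth, with $\vartheta=0$
on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. For small $\varepsilon>0$
put
\[
b=\vartheta(\rho/\varepsilon),\qquad a=e\cdot\nabla b,\qquad
Q^\varepsilon(u)=\int_X(au+b\pi),
\]
where $e$ is a smooth vector field equal to $\nabla\rho$ near $\partial B$.
Then $\nabla b=ae$. Since $s$ is smooth,
$(Q^\varepsilon\otimes Q^\varepsilon)(s)$ tends to $(Q\otimes Q)(s)$ as
$\varepsilon\to0$. For a solution $u$, (\ref{E:system}) and integration by
parts give
\[
Q^\varepsilon(\partial_tu)=\int_X\bigl(\dv(aY)\,u+a\,(Y\cdot e)\,\pi\bigr).
\]
Here we could replace $\nu e-\beta$ by $Y$ because $\dv(a\partial_\phi)=0$
and $e\cdot\partial_\phi=0$. By symmetry of $s$ it follows that
\[
(Q^\varepsilon\otimes Q^\varepsilon)(s)=2\int_XaY\cdot\Psi b,\qquad
\Psi=-\nabla(c_{uu}\,e\cdot\nabla+c_{u\pi})
+e\,(c_{\pi u}\,e\cdot\nabla+c_{\pi\pi}).
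\]
The vector valued operator $\Psi$ has order one and principal symbol
$\frac12(k\,(e\cdot k)/|k|+|k|e)$. For $k$ parallel to $e$ this equals $|k|e$.

The functions $b$ form a bounded family of distributions conormal to
$\partial B$. Indeed, at large frequency $k$ their amplitudes are
$\widehat{\vartheta'}(\varepsilon k)/ik$, which are bounded in the symbol class
$S^{-1}$. On such a family $\Psi$ acts by its principal symbol on the conormal
bundle, up to amplitudes which are again bounded in $S^{-1}$
\cite[Sect.~18.2]{Hor}. Those give functions bounded in $L^2$. Near
$\partial B$ we thus have
\[
\Psi b=\varepsilon^{-1}\psi(\rho/\varepsilon)\,e+O_{L^2}(1),\qquad
\psi(y)=\frac1\pi\,{\rm p.v.}\!\int\frac{\vartheta'(y')}{y-y'}\,dy' ,
\]
since $\psi$ is the result of applying the multiplier $|k|$ to $\vartheta$.
By (\ref{E:Y}), $\|aY\|_{L^2}=O(\varepsilon^{1/2})$, so the remainder drops out
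in the limit. Also $a\,Y\cdot e=\kappa_iy\vartheta'(y)+O(\varepsilon)$ with
$y=\rho/\varepsilon$. Hence
\[
D\cA^2=\sum_i\kappa_i\cA_i\ \frac1\pi\,{\rm p.v.}\!\iint
\frac{y\,\vartheta'(y)\vartheta'(y')}{y-y'}\,dy\,dy' .
\]
Symmetrizing in $y$ and $y'$ shows that the double integral is $\frac12$.
\end{proof}

\subsection{Infrared power counting}
The growth in time is governed by the dependence on constant shifts of the
field. We say that an operator series $J=\sum_k\lambda^kJ_k$ has \emph{type}
$r$ if
\[
(\ad\delta)^{r+(q-1)k+1}J_k=0\qquad\text{for all }k .
\]
By the Leibniz rule types add under products. In particular the series of
type $0$ form an algebra, which contains the inverse of each of its elements
$1+O(\lambda)$.

\begin{Lemma}\label{L:type}
The series $\cG$, $\Xi$, $\Xi^{-1}$ and $\tilde\cG$ have type $0$. For
$A=(\varphi^r)_{int}(f)$ the series $A^\sharp$ has type $r$.
\end{Lemma}
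\begin{proof}
Put $V_z(\varphi)=V(\varphi+z)-V(z)$. It has degree $q-1$ in $z$. By {\bf P4},
\[
e^{z\partial}S(F-\lambda gV)=e^{-i\lambda V(z)\int g}\,
S(F(\cdot+z)-\lambda gV_z),
\]
where $\int g$ is the space-time integral. In $A$ the scalar phases cancel, so
the coefficient $e^{z\partial}A_k$ has degree at most $r+(q-1)k$ in $z$. In
$K$ they contribute a multiple of the identity, and the rest of
$e^{z\partial}K_k$ has degree at most $(q-1)k$. Thus
$\partial^{r+(q-1)k+1}A_k=0$, and $\partial^{(q-1)k+1}K_k$ is a scalar.

Since $\partial$ is a derivation, $[\delta,A^\sharp]=-(\partial A)^\sharp$, and
likewise for right multiplication. Scalars drop out of the commutator in
(\ref{E:gen}), and $\cG_0$ commutes with $\delta$. This proves the claim for
$A^\sharp$ and $\cG$. Finally $T_t$ and $\Pi$ commute with $\delta$. So
(\ref{E:Z}) shows that $\lambda^kZ_k$ has type $0$ if $\cG'$ has, and the
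induction of Theorem~\ref{T:split} stays within type $0$.
\end{proof}

\subsection{The evolution equation and its leading part}
Let $L$ and $\hat A$ be the series of operators on $\CC[z]$ whose transposes
are the restrictions to $\cC$ of $\tilde\cG$ and of
$\Pi\,\Xi^{-1}A^\sharp\,\Xi$. For a state $\omega$ put
$\mu=\Pi\,\Xi^{-1}\omega$. It satisfies $\mu(1)=1$.

\begin{Thm}\label{T:markov}
The operator $L$ does not depend on the state and has the form
\begin{equation}\label{E:KM}
L=D\partial_z^2+\sum_{k\ge1}\lambda^k\sum_{j\ge1}a_{kj}(z)\,\partial_z^j,
\qquad\deg a_{kj}\le(q-1)k .
\end{equation}
The term of degree $q-1$ in $a_{11}$ is $-\gamma V_q'$. For
$A^{(1)},\dots,A^{(n)}\in\mathfrak A$ and $t_1,\dots,t_n\ge0$, at every order
in $\lambda$ and for some exponent $b$,
\begin{multline}\label{E:markov}
\omega\bigl(A^{(1)}_{t_1}A^{(2)}_{t_1+t_2}\cdots
A^{(n)}_{t_1+\dots+t_n}\bigr)
=\mu\bigl(e^{t_1L}\hat A^{(1)}\cdots e^{t_nL}\hat A^{(n)}1\bigr)\\
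+O\bigl((1+\max_jt_j)^b\,e^{-\alpha_0\min_jt_j}\bigr).
\end{multline}
At each order the first term is a polynomial in the $t_j$.
\end{Thm}
\begin{proof}
Every linear operator on $\CC[z]$ is uniquely of the form
$\sum_{j\ge0}a_j(z)\partial_z^j$ with polynomials $a_j$, and $\ad\partial_z$
differentiates the $a_j$. So Lemma~\ref{L:type} gives the degree bounds.
Terms with $j=0$ are absent because $\tr\tilde\cG=0$, and the order
$\lambda^0$ is read off from (\ref{E:free}).

By Theorem~\ref{T:split}, the first order $L_1$ has the transpose
$\Pi\cG_1\Pi$, and $\cG_1$ is the transpose of $F\mapsto i[K_1,F]$. Put
$f=\dot\chi h$ and let $V^{(q)}$ be the constant $q$-th derivative of $V$.
Applying $(\ad\partial)^{q-1}$ to this map gives
\[
F\longmapsto iV^{(q)}[\varphi(f),F]=-V^{(q)}\langle F^{(1)},Ef\rangle .
\]
The transpose sends $u$ to the sequence $-V^{(q)}n\Sym(Ef\otimes u_{n-1})$.
The projection $\Pi$ replaces $Ef$ by $pEf$, which equals $\gamma$ by
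(\ref{E:drift}). Hence
$(\ad\partial_z)^{q-1}L_1=-\gamma V^{(q)}\partial_z$, which is the statement
about $a_{11}$.

The left side of (\ref{E:markov}) equals
$\tr\bigl(A^{(n)\sharp}M_{t_n}\cdots A^{(1)\sharp}M_{t_1}\omega\bigr)$. Insert
\[
M_t=\Xi(\tilde M_t\Pi+\tilde M_t\Pi^\perp)\Xi^{-1}
\]
and use $\tr=\tr\Pi\,\Xi^{-1}$. By Theorem~\ref{T:split}, each term containing
$\Pi^\perp$ obeys the error bound.

Give the monomial $\lambda^kz^a\partial_z^j$ the \emph{weight} $a-j-qk$. By
(\ref{E:KM}) every term of $L$ has weight at most $-2$, while $\lambda^kz^a$ has
weight at least $-qk$. So at each order the power series $e^{tL}$ terminates
on each polynomial. Its transpose solves (\ref{E:duhamel}) on $\cC$ and hence
equals $\tilde M_t$ there. This identifies the remaining term.
\end{proof}

For $n=1$ the error is $O(e^{-\alpha t})$. It remains to find the leading
terms. Let
\[
L_*=D\partial_z^2-\lambda\gamma V_q'(z)\partial_z
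\]
be the generator of (\ref{E:langevin}).

\begin{Thm}[Main Theorem, part (B)]\label{T:leading}
Let $A^{(j)}=(\varphi^{r_j})_{int}(f_j)$ with $\int f_j=1$, and put
$r=\sum_jr_j$. Let $C_k(t_1,\dots,t_n)$ be the coefficient of $\lambda^k$ on
the left side of {\rm(\ref{E:markov})}, in any Hadamard state. Then for
$s_1,\dots,s_n>0$
\[
\sum_k\lambda^k\lim_{t\to\infty}t^{-(r+qk)/2}\,C_k(ts_1,\dots,ts_n)
=\bigl(e^{s_1L_*}z^{r_1}\cdots e^{s_nL_*}z^{r_n}\bigr)\big|_{z=0}.
\]
\end{Thm}
\begin{proof}
In (\ref{E:KM}) a term with indices $k,j$ has weight at most $-k-j$. So
$L-L_*$ contains only weights $\le-3$. For $A=(\varphi^l)_{int}(f)$ with
$\int f=1$, Lemma~\ref{L:type} shows that the terms $\lambda^kz^a\partial_z^j$
of $\hat A$ have weight at most $l-k-j$. Since $\partial^lA_0=l!$, we have
$(\ad\partial_z)^l\hat A_0=l!$. So $\hat A-z^l$ contains only weights
$\le l-1$.

Put $\varepsilon=t^{-1/2}$. In (\ref{E:markov}) replace $\lambda$ by
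$\varepsilon^q\lambda$, and conjugate all operators with the substitution
$z\mapsto z/\varepsilon$. A term of weight $d$ is then multiplied by
$\varepsilon^{-d}$. Thus $ts_jL$ becomes $s_jL_*+O(\varepsilon)$, and
$\varepsilon^{r_j}\hat A^{(j)}$ becomes $z^{r_j}+O(\varepsilon)$. The
functional $\mu$ becomes
\[
v\longmapsto\sum_k\varepsilon^{qk}\lambda^k\mu^{(k)}\bigl(v(\varepsilon z)\bigr)
=v(0)+O(\varepsilon),
\]
where $\mu^{(k)}$ are its coefficients. At a fixed order only finitely many
terms contribute, so we may pass to the limit. The error in
(\ref{E:markov}) vanishes exponentially.
\end{proof}

The right side is the perturbation series for the moment
$\mathbb E\,[Z_{s_1}^{r_1}Z_{s_1+s_2}^{r_2}\cdots]$ of the process
(\ref{E:langevin}) with $Z_0=0$. Together with Proposition~\ref{P:D}, this
completes the proof of the Main Theorem. For $V=\varphi^4/4!$, for example,
the leading terms in the expectation value of $\varphi^2$ are
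\[
2Dt-\tfrac43\lambda\gamma D^2t^3+\cdots .
\]
On de Sitter space this reads $H^3t/4\pi^2-\lambda H^5t^3/144\pi^4+\cdots$, in
agreement with \cite{TW}.

\section{Summary and Outlook}

On Kerr--de Sitter backgrounds the late-time behaviour of renormalized
perturbation theory is decided by the classical wave equation. If all
classical solutions decay, the interacting field forgets its initial state
and settles down to a unique radiating state. If the constants survive, they
produce all the secular terms. The leading ones are those of a diffusion
with $D=\bar T/\cA$, where $\bar T$ is the mean of the horizon temperatures
$\kappa_i/2\pi$ weighted by area.

The proof of (A) uses only the causal structure of $N$ and
Proposition~\ref{P:decay}. It therefore applies to every mass for which mode
stability holds.

Several questions are not answered here. All our results concern formal
power series, and in particular we do not show that the massless field
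reaches the equilibrium distribution of the Langevin equation. Backgrounds
which approach Kerr--de Sitter only asymptotically would require control of
$K$ as a function of the metric. For $\Lambda=0$ the exterior is not
spatially compact and there is no spectral gap, so our theorem does not
decide whether the growth reported in \cite{AGP} occurs there.

\end{document}
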